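\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Nq}{\mathrm{N}\mathfrak{q}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}
\newcommand{\cf}{\textit{cf. }}

\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]
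\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Modular symbols and the integral homology of Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first homology of a modular curve is generated by modular symbols. We prove that Manin's two-dimensional modular symbols generate the integral second homology of a Hilbert modular surface, relative to its boundary, up to an Eisenstein quotient. The result holds for $\GL_2$ over every number field of unit rank one, with no condition on the level or on the residue characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}\label{section_introduction}

Manin \cite{Manin1} showed that the paths joining two cusps generate the integral homology of a modular curve. The integrals of a cusp form along these paths compute its twisted $L$-values, and so these values determine its period lattice. This is the starting point of the non-vanishing theorems modulo $p$ of Stevens \cite{Stevens} and Ash--Stevens \cite{Ash_Stevens}, which Namikawa \cite{Namikawa} and Kwon \cite{Kwon} carried over to imaginary quadratic fields. Over any other number field there are infinitely many units, and the cycles which compute twisted $L$-values, also due to Manin \cite{Manin2} in the totally real case, have dimension at least two. Unlike paths, they cannot be concatenated, and there is no evident reason why they should generate the homology. To our knowledge, integral generation has not been established over any such field. We prove it here, away from the Eisenstein ideals, whenever these cycles have dimension two.

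Let $F$ be a number field with exactly two infinite places, that is a real quadratic, a complex cubic or a totally imaginary quartic field. Write $\OO$ for its ring of integers and $\A$ for its ring of finite adeles. Let $G \subset \GL_2(F)$ be the group of matrices whose determinant is positive at every real place. It acts on the product $\mathfrak{H}$ of a hyperbolic plane for each real place and a hyperbolic $3$-space for each complex place. For a compact open subgroup $K \subset \GL_2(\A)$ and $g \in \GL_2(\A)$, let $\Gamma_{g,K}$ be the image of $G \cap gKg^{-1}$ in $\PGL_2(F)$. We have
$$Y_K := G \backslash (\mathfrak{H} \times \GL_2(\A)/K) = \bigsqcup_g \Gamma_{g,K} \backslash \mathfrak{H},$$
where $g$ runs through the finite set $G \backslash \GL_2(\A)/K$. When $F$ is real quadratic, $Y_K$ is a Hilbert modular surface.

Let $\St$ be the group of divisors of degree zero on $\PP(F)$, and put
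$$H_2(Y_K, \partial, \Z) = \bigoplus_g H_1(\Gamma_{g,K}, \St).$$
This is the homology of the orbifold $Y_K$ relative to its Borel--Serre boundary. It agrees with singular homology if the groups $\Gamma_{g,K}$ are torsion-free, and in general after inverting the orders of their finite subgroups. For $\delta \in G$ and $k \in K$, translation by $\delta$ identifies the summands attached to $g$ and to $\delta g k$.

From now on, $N \geq 1$ is an integer and $K$ is a group with $K(N) \subset K \subset \GL_2(\widehat{\OO})$, where $K(N)$ is the principal congruence subgroup of level $N$. We abbreviate $\Gamma_{g,K}$ to $\Gamma_g$. If $\alpha \neq \beta$ are in $\PP(F)$, the subgroup $\Gamma_g(\alpha, \beta)$ of $\Gamma_g$ fixing $\alpha$ and $\beta$ is isomorphic to a subgroup of finite index in $\OO^{\times}$. The map $\Z \to \St$ sending $1$ to $(\beta) - (\alpha)$ induces a homomorphism
$$\Gamma_g(\alpha, \beta) = H_1(\Gamma_g(\alpha, \beta), \Z) \longrightarrow H_2(Y_K, \partial, \Z), \qquad \gamma \longmapsto \{\alpha, \beta; \gamma\}_g .$$
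If $\gamma$ has infinite order, the \emph{modular symbol} $\{\alpha, \beta; \gamma\}_g$ is the class of a cylinder: the product of the geodesics from $\alpha$ to $\beta$ in the two factors of $\mathfrak{H}$, divided by $\gamma$. Let
$$\MM_K \subset H_2(Y_K, \partial, \Z)$$
be the subgroup generated by the symbols $\{\alpha, \infty; \gamma\}_g$ with $\alpha \in F$ and $g$ diagonal. These are the cycles which occur in the Mellin transforms of the twists of a modular form.

Let $\T = \Z[T_{\q}, S_{\q}^{\pm 1} : \q \nmid N]$ be the Hecke algebra. Here $T_{\q}$ and $S_{\q}$ are the double cosets of $\smat{\varpi}{0}{0}{1}$ and $\smat{\varpi}{0}{0}{\varpi}$, for a uniformizer $\varpi$ at the prime $\q$ of $F$. We shall see that $\MM_K$ is stable under $\T$. Let $\m$ be a maximal ideal of $\T$ with finite residue field $\kappa$. We call $\m$ \emph{Eisenstein} if there is a character $\chi$ of a narrow ray class group of $F$, with values in $\overline{\kappa}^{\times}$, such that
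\begin{equation}\label{eq_eisenstein}
\chi(\q)\, T_{\q}^2 = (\chi(\q) + \Nq)^2 \, S_{\q} \quad \text{in } \overline{\kappa}
\end{equation}
for all but finitely many $\q$.

\begin{thm}\label{main_thm}
Let $\m$ be a maximal ideal of $\T$ with finite residue field of characteristic $p \geq 2$. Assume that $\m$ is not Eisenstein.
\begin{enumerate}
\item\label{main_thm_i} We have $(\MM_K)_{\m} = H_2(Y_K, \partial, \Z)_{\m}$.
\item\label{main_thm_ii} A class in $H^2_c(Y_K, \Fp)_{\m}$ which vanishes on $\MM_K$ is zero.
\end{enumerate}
\end{thm}

\begin{rems}\label{rems_main}
\begin{enumerate}
\item\label{rem_galois} Suppose that there is an irreducible continuous representation $\overline{\rho} : \Gal(\overline{F}/F) \to \GL_2(\overline{\kappa})$ whose Frobenius polynomials are $X^2 - T_{\q}X + \Nq\, S_{\q}$ for almost all $\q$. Then $\m$ is not Eisenstein. Indeed, (\ref{eq_eisenstein}) and Chebotarev's theorem would give a character $\mu$ such that the ratio of the eigenvalues of $\overline{\rho}(\sigma)$ is $\mu(\sigma)^{\pm 1}$ for all $\sigma$. The projective image of $\ker \mu$ would be a normal $p$-subgroup, hence trivial by irreducibility. The projective image of $\overline{\rho}$ would then be cyclic, which is absurd.
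\item In characteristic zero, the fact that a newform has a non-zero integral over some modular symbol follows from Rohrlich's non-vanishing theorem \cite{Rohrlich}. That analytic argument does not control the primes dividing these integrals, and it does not apply to torsion classes. Theorem \ref{main_thm} (\ref{main_thm_ii}) includes the classes which do not lift to characteristic zero.
\item The generation theorem of Ash--Rudolph \cite{Ash_Rudolph} concerns $H_0(\Gamma_g, \St)$, to which no cusp form over our fields contributes. Cuspidal classes over these fields have been computed by means of \emph{triples} of cusps in \cite{GY1}, \cite{GY2} and \cite{GHY}. The Hilbert modular symbols of Horozov \cite{Horozov}, which are geodesic triangles and diangles, are also different from the ones considered here.
\item The Eisenstein ideals have to be excluded. If $F$ is real quadratic, the cyclic orientation of triples of points at a real place is a $G$-invariant cocycle on $\PP(F)$. By the exact sequence (\ref{eq_ext}) below, it defines a class in $H^2_c(Y_K, \R)$ vanishing on $\MM_K$. Its image in $H^2(Y_K, \R)$ is a non-zero multiple of the class of the area form of one factor of $\mathfrak{H}$, which is non-zero (\cf \cite[Chapter III]{Freitag}). Proposition \ref{prop_tower} gives a constraint on such classes which is valid without any localization.
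\item Over a field with $d \geq 3$ infinite places the modular symbols have dimension $d$. We do not treat this case: our proof depends on a property of three points of $\PP$ (Lemma \ref{key_lem}) for which we know no substitute with more points.
\end{enumerate}
\end{rems}

Theorem \ref{main_thm} determines the periods of Hilbert modular forms. Let $F$ be real quadratic, and let $f$ be a cuspidal Hilbert newform of weight $(2,2)$, of level $K = K_1(\mathfrak{n})$ and with any central character. Let $E \subset \CC$ be a number field containing its Hecke eigenvalues, $\p$ a prime of $E$ and $R \subset E$ the valuation ring of $\p$. For each sign $s \in \{\pm 1\}^2$, the form $f$ gives a class $\omega_f^s \in H^2_c(Y_K, \CC)$, which spans a line defined over $E$ (\cf \cite{Hida}). The integrals of $\omega_f^s$ over $H_2(Y_K, \partial, \Z)$ therefore span a free $R$-module $R \cdot \Omega_f^s \subset \CC$ of rank one. Its generator $\Omega_f^s$ is the \emph{canonical period} of $f$ at $\p$.

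\begin{thm}\label{thm_periods}
Assume that the Galois representation of $f$ modulo $\p$ is absolutely irreducible. For every sign $s$, there is a modular symbol $\{\alpha, \infty; \gamma\}_g$, with $g$ diagonal, such that
$$\frac{1}{\Omega_f^s} \int_{\{\alpha, \infty; \gamma\}_g} \omega_f^s \ \in \ R^{\times}.$$
\end{thm}

\begin{rems}
\begin{enumerate}
\item The prime $\p$ may divide $2$, the level or the discriminant of $F$. We assume neither that $f$ is ordinary nor that its residual image is large.
\item These normalized integrals are the coefficients of the Mazur--Tate elements of $f$, which lie in the group rings of the ray class groups of $F$ and interpolate the twisted central $L$-values (\cf \cite{Manin2}, \cite{Bergunde_Gehrmann}). Theorem \ref{thm_periods} says that these elements are not all divisible by $\p$.
\item Over $\Q$, Ash and Stevens obtain moreover a single twisted $L$-value which is a unit. We do not prove this, since we have no control on the $p$-part of the order of the ray class group in which our non-zero Mazur--Tate element lives.
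\end{enumerate}
\end{rems}

Section \ref{section_reminders} collects the standard facts that we need on the cohomology of $Y_K$. In section \ref{section_cocycles}, we represent a class vanishing on $\MM_K$ by a function on triples of cusps, and we show that finitely many orbits of triples determine its image in $H^2(Y_K)$. The theorems are proved in section \ref{section_proof}, where we use a unit of $F$ to show that such a class becomes invariant under $\SL_2$ at an auxiliary prime once the level is raised.

\section{Reminders on the cohomology of congruence subgroups}\label{section_reminders}

Let $A$ be an abelian group. The cohomology groups of $Y_K$, of its boundary and with compact support are
\begin{gather*}
H^i(Y_K, A) = \bigoplus_g H^i(\Gamma_g, A), \qquad H^i(\partial Y_K, A) = \bigoplus_g \Ext^i_{\Gamma_g}(\Z[\PP(F)], A), \\
H^i_c(Y_K, A) = \bigoplus_g \Ext^{i-1}_{\Gamma_g}(\St, A).
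\end{gather*}
They fit in an exact sequence
\begin{equation}\label{eq_boundary}
H^{i-1}(\partial Y_K, A) \to H^i_c(Y_K, A) \to H^i(Y_K, A) \to H^i(\partial Y_K, A).
\end{equation}
By \cite{Borel_Serre}, the groups $\Gamma_g$ are finitely presented and the integral homology groups of $Y_K$ and of its boundary are finitely generated. The universal coefficient theorem gives a surjection
\begin{equation}\label{eq_uct}
H^2_c(Y_K, A) \to \Hom(H_2(Y_K, \partial, \Z), A).
\end{equation}
Let $Z_K = F^{\times} \cap K$. Shapiro's lemma identifies $H_2(Y_K, \partial, \Z)$ with $H_1(G/Z_K, \St \otimes \Z[\GL_2(\A)/K])$, and describes the cohomology groups in the same way. A double coset $\bigsqcup_j b_j K$ acts on all of them through the map $gK \mapsto \sum_j g b_j K$. The maps (\ref{eq_boundary}) and (\ref{eq_uct}) are $\T$-equivariant.

We view a class $\xi \in H^i(Y_K, A)$ as a $G$-equivariant family of classes $\xi_g \in H^i(\Gamma_g, A)$, indexed by $g \in \GL_2(\A)/K$. The direct limit over all levels
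$$\widetilde{H}^i(A) = \varinjlim_{K'} H^i(Y_{K'}, A)$$
carries an action of $\GL_2(\A)$, given by $(h\xi)_g = \xi_{gh}$. We shall use the two following facts, valid for any compact open subgroup $K'$.
\begin{itemize}
\item[(a)] By strong approximation for $\SL_2$, the determinant identifies $G \backslash \GL_2(\A)/K'$ with the finite abelian group $\A^{\times}/\det(G)\det(K')$.
\item[(b)] Let $\zeta \in H^i(Y_{K'}, A)$. Suppose that for each $g$ in a set of representatives of $G \backslash \GL_2(\A)/K'$, the class $\zeta_g$ restricts to zero on $\Gamma_{g,K''}$ for some open subgroup $K'' \subset K'$. Then $\zeta$ is zero in $\widetilde{H}^i(A)$. Indeed, we may take $K''$ independent of $g$ and normal in $K'$, and then $\Gamma_{gk,K''} = \Gamma_{g,K''}$ for all $k \in K'$.
\end{itemize}

If $N'$ is a multiple of $N$ and $K' = K(N')$, then $Y_{K'} \to Y_K$ is a Galois covering of orbifolds with finite group $\Delta = K/K'Z_K$. There is a Hochschild--Serre spectral sequence
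\begin{equation}\label{eq_HS}
H^i(\Delta, H^j(Y_{K'}, A)) \Longrightarrow H^{i+j}(Y_K, A),
\end{equation}
and a similar one for the boundary. Both are equivariant for $T_{\q}$ and $S_{\q}$ when $\q \nmid N'$.

Let $V$ be a finite-dimensional $\Fp$-vector space with commuting operators $T_{\q}$ and $S_{\q}^{\pm 1}$, defined for almost all $\q$. We say that $V$ is \emph{Eisenstein} if each of its systems of eigenvalues satisfies (\ref{eq_eisenstein}), for some $\chi$ and almost all $\q$. This property passes to subquotients and to extensions. If a finite group $\Delta$ acts on $V$ and commutes with the operators, it also passes from $V$ to $H^i(\Delta, V)$, which is a subquotient of a finite sum of copies of $V$.

\begin{lem}\label{lem_eisenstein}
The following spaces are Eisenstein.
\begin{enumerate}
\item\label{lem_eisenstein_i} Any finite-dimensional $\T$-stable subspace of $\widetilde{H}^i(\Fp)^K$ which is fixed pointwise by $\SL_2(F_{\q})$ for almost all $\q$.
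\item\label{lem_eisenstein_ii} The spaces $H^0(Y_K, \Fp)$, $H^0(\partial Y_K, \Fp)$ and $H^1(\partial Y_K, \Fp)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\xi$ is fixed by $\GL_2(\OO_{\q})$ and $\SL_2(F_{\q})$, then for $b \in \GL_2(F_{\q})$ the class $b\xi$ depends only on the valuation of $\det b$. Hence $T_{\q}^2 \xi = (1+\Nq)^2 S_{\q} \xi$, which proves (\ref{lem_eisenstein_i}) with $\chi = 1$.

The space $H^0(\partial Y_K, \overline{\mathbf{F}}_p)$ consists of the functions on $B \backslash \GL_2(\A)/K$, where $B$ is the group of upper triangular matrices in $G$. As $F$ is dense in $\A$, these functions are left invariant under the upper unipotent subgroup of $\GL_2(\A)$. The diagonal matrices of $\GL_2(\A)$ act on them by left translation and commute with $\T$. Every system of eigenvalues of $\T$ is thus realized by a function on which the diagonal matrices act through a pair $(\psi_1, \psi_2)$ of narrow ray class characters. For almost all $\q$ we get $T_{\q} = \Nq\, \psi_1(\q) + \psi_2(\q)$ and $S_{\q} = \psi_1(\q)\psi_2(\q)$, so that (\ref{eq_eisenstein}) holds with $\chi = \psi_2/\psi_1$. This deals with $H^0(\partial Y_K, \Fp)$ and its subspace $H^0(Y_K, \Fp)$.

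A class in $H^1(\partial Y_K, \Fp)$ is a finite family of homomorphisms from stabilizers of cusps to $\Fp$. After moving the cusp to $\infty$, the stabilizer contains all the maps $z \mapsto uz+b$ with $u \in U$ and $b \in \mathfrak{a}$, for some subgroup $U \subset \OO^{\times}$ of finite index and some non-zero ideal $\mathfrak{a}$. Any homomorphism to $\Fp$ kills those with $u \in U^p$ and $b \in p\mathfrak{a}$. By Chevalley's theorem \cite{Chevalley}, every subgroup of finite index in $\OO^{\times}$ contains all the units congruent to $1$ modulo some positive integer. So $H^1(\partial Y_K, \Fp)$ maps to zero in $H^1(\partial Y_{K'}, \Fp)$ for some $K' = K(N')$. It is therefore equal to $H^1(\Delta, H^0(\partial Y_{K'}, \Fp))$, which is Eisenstein.
\end{proof}

\section{From modular symbols to cocycles on the cusps}\label{section_cocycles}

We use a variant of the complex of configurations of points on the projective line, familiar from the study of the homology of $\SL_2$ (\cf \cite{Dupont_Sah}). For $g \in \GL_2(\A)$, let $P_g$ be the set of $x \in \PP(F)$ whose image in $\prod_{\q} \PP(F_{\q})$ lies in $gK\cdot\infty$. This is a non-empty open condition on $x$, which involves only the primes dividing $N$. In particular $P_g$ is infinite, and
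\begin{equation}\label{eq_P}
P_{\delta g k} = \delta P_g, \qquad P_{gb} = P_g
\end{equation}
for all $\delta \in G$, $k \in K$ and all $b \in \GL_2(\A)$ with trivial components at the primes dividing $N$.

Let $C_n(g)$ be the free abelian group on the tuples $(x_0, \dots, x_n)$ of distinct points of $\PP(F)$, at most one of which lies outside $P_g$. With the usual boundary map, $C_{\bullet}(g)$ is a resolution of $\Z$ by $\Gamma_g$-modules: a cycle is the boundary of its cone from any point of $P_g$ not occurring in it.

An \emph{$n$-cocycle} is a homomorphism $c : C_n(g) \to A$ vanishing on $\partial C_{n+1}(g)$. If $c$ is invariant under a subgroup $\Gamma' \subset \PGL_2(F)$ preserving $P_g$, it has a class $[c] \in H^n(\Gamma', A)$. This class is represented by $c \circ \phi_n$, where $L_{\bullet}$ is any free resolution of $\Z$ over $\Z[\Gamma']$ and $\phi : L_{\bullet} \to C_{\bullet}(g)$ is any equivariant chain map lifting the identity of $\Z$.

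\begin{prop}\label{prop_cocycle}
\begin{enumerate}
\item\label{prop_cocycle_i} The group $\MM_K$ contains $\{\alpha, \beta; \gamma\}_g$ whenever $\alpha$ or $\beta$ lies in $P_g$. It is stable under $\T$.
\item\label{prop_cocycle_ii} Let $\xi \in H^n_c(Y_K, A)$. Assume either that $n=1$, or that $n=2$ and $\xi$ vanishes on $\MM_K$. There are $n$-cocycles $c_g : C_n(g) \to A$, for $g \in \GL_2(\A)$, such that
\begin{equation}\label{eq_equivariance}
c_{\delta g k}(\delta x_0, \dots, \delta x_n) = c_g(x_0, \dots, x_n) \qquad (\delta \in G, \ k \in K)
\end{equation}
and such that the image of $\xi$ in $H^n(Y_K, A)$ is the family $([c_g])_g$.
\end{enumerate}
\end{prop}
\begin{proof}
Exchanging $\alpha$ and $\beta$ changes the sign of the symbol, so we may suppose that $\beta \in P_g$. Choose $\delta \in \SL_2(F)$ with $\delta \beta = \infty$. There is $k \in K$ such that $\delta g k$ fixes $\infty$, so that $\delta g k = \smat{1}{x}{0}{1} d$ with $x \in \A$ and $d$ diagonal. Multiplying $\delta$ on the left by $\smat{1}{-x'}{0}{1}$, with $x' \in F$ close to $x$, we get $\delta g \in dK$. Then $\{\alpha, \beta; \gamma\}_g = \{\delta \alpha, \infty; \delta \gamma \delta^{-1}\}_d$ belongs to $\MM_K$.

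Since $\infty \in P_d$ for $d$ diagonal, it follows from Shapiro's lemma that $\MM_K$ is the image of $H_1(G/Z_K, \Z[\mathcal{E}])$, where $\mathcal{E}$ is the set of triples $(\alpha, \beta, gK)$ with $\alpha \neq \beta$ and $\beta \in P_g$, and such a triple is sent to $((\beta) - (\alpha)) \otimes gK$. By (\ref{eq_P}), the algebra $\T$ acts on $\Z[\mathcal{E}]$ compatibly with this map. This proves (\ref{prop_cocycle_i}).

For (\ref{prop_cocycle_ii}), it is enough to find a $\Gamma_g$-invariant cocycle with the required class for $g$ in a set of representatives of $G \backslash \GL_2(\A)/K$, since (\ref{eq_equivariance}) then defines $c_g$ for every $g$. If $n=1$, the component of $\xi$ at $g$ is an invariant homomorphism on $\St = C_1(g)/\partial C_2(g)$, that is an invariant $1$-cocycle. If $n=2$, we use the exact sequence
$$0 \to C_2(g)/\partial C_3(g) \to C_1(g) \to \St \to 0 .$$
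By Shapiro's lemma, it gives an exact sequence
\begin{equation}\label{eq_ext}
\Hom_{\Gamma_g}(C_2(g)/\partial C_3(g), A) \to \Ext^1_{\Gamma_g}(\St, A) \to \prod_{(\alpha, \beta)} \Hom(\Gamma_g(\alpha, \beta), A),
\end{equation}
where $(\alpha, \beta)$ runs through the orbits of $\Gamma_g$ on the basis of $C_1(g)$. The second map is evaluation on the symbols $\{\alpha, \beta; \gamma\}_g$. By (\ref{prop_cocycle_i}) it kills the component of $\xi$, which therefore comes from an invariant $2$-cocycle. In both cases the image of $\xi$ in $H^n(\Gamma_g, A)$ is obtained from the cocycle by the connecting maps of the resolution $C_{\bullet}(g)$. It is thus the class of the cocycle, up to a sign which we absorb in $c_g$.
\end{proof}

The next lemma allows us to test the vanishing of a class on few triangles, all in the same position.

\begin{lem}\label{lem_finite}
Let $\Gamma \subset \Gamma_g$ be a subgroup of finite index, and let $X_0, X_1, X_2$ be disjoint non-empty $\Gamma$-stable subsets of $P_g$. There is a finite set $\Sigma \subset X_0 \times X_1 \times X_2$ with the following property. Let $\Gamma' \subset \Gamma$ be any subgroup, let $n \in \{1,2\}$ and let $c$ be a $\Gamma'$-invariant $n$-cocycle. If $c$ vanishes on the $n$-dimensional faces of all the triangles in $\Gamma \cdot \Sigma$, then $[c] = 0$ in $H^n(\Gamma', A)$.
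\end{lem}
\begin{proof}
Let $D_{\bullet} \subset C_{\bullet}(g)$ be the subcomplex spanned by the elements of $X_0 \times X_1 \times X_2$ and their faces. Its augmented complex is, up to a shift, the tensor product of the three surjections $\Z[X_i] \to \Z$. Hence
$$D_2 \to D_1 \to D_0 \to \Z \to 0$$
is exact. As $\Gamma$ is finitely presented, $\Z$ has a free resolution $L_{\bullet}$ over $\Z[\Gamma]$ in which $L_0$, $L_1$ and $L_2$ are finitely generated. By the exactness above, we can construct a $\Gamma$-equivariant chain map $\phi : L_{\bullet} \to C_{\bullet}(g)$, lifting the identity of $\Z$, with $\phi_n(L_n) \subset D_n$ for $n \leq 2$. Choose $\Sigma$ so that every tuple occurring in the image of a basis element of $L_1$ or $L_2$ is a face of a triangle in $\Sigma$. The hypothesis on $c$ then gives $c \circ \phi_n = 0$. Since $L_{\bullet}$ is also a free resolution over $\Z[\Gamma']$, we get $[c] = 0$.
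\end{proof}

\section{Proofs of the theorems}\label{section_proof}

In his solution of the congruence subgroup problem for $\SL_2$, Serre \cite{Serre} makes use of diagonal matrices whose entries are units congruent to $1$ modulo a given ideal. We attach a conjugate of such a matrix to each side of a triangle of cusps. What allows us to pass from the sides to the triangle is that the three matrices agree at a fourth cusp. We regard the points of $\PP(F)$ as lines in $F^2$, the point $x \in F$ being the line through the column vector $(x,1)$.

\begin{lem}\label{key_lem}
Let $x_0, x_1, x_2 \in \PP(F)$ be distinct, and let $\eta_0, \eta_1, \eta_2 \in F^{\times}$ be distinct. For $i<j$, let $t_{ij} \in \GL_2(F)$ act by $\eta_i$ on the line $x_i$ and by $\eta_j$ on the line $x_j$. There are points $y, y' \in \PP(F)$, both different from $x_0$, $x_1$ and $x_2$, such that
$$t_{01}\, y = t_{02}\, y = t_{12}\, y = y'.$$
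\end{lem}
\begin{proof}
Choose non-zero vectors $v_i$ in the lines $x_i$ with $v_0+v_1+v_2=0$, and put
$$w = \eta_0^{-1} v_0 + \eta_1^{-1} v_1 + \eta_2^{-1} v_2, \qquad w' = \eta_0 v_0 + \eta_1 v_1 + \eta_2 v_2 .$$
Let $i<j$ and let $k$ be the third index. Eliminating $v_k$, we find
$$w = (\eta_i^{-1} - \eta_k^{-1}) v_i + (\eta_j^{-1} - \eta_k^{-1}) v_j, \qquad w' = (\eta_i - \eta_k) v_i + (\eta_j - \eta_k) v_j .$$
The four coefficients are non-zero, so $w$ and $w'$ lie neither on $x_i$ nor on $x_j$. These formulas also show that $t_{ij} w = -\eta_k^{-1} w'$. We take for $y$ and $y'$ the lines through $w$ and $w'$.
\end{proof}

\subsection{Invariance at an auxiliary prime}

For a prime number $\ell$, put $F_{\ell} = F \otimes \Q_{\ell}$ and $\OO_{\ell} = \OO \otimes \Z_{\ell}$. The case $n=1$ of the following result is a weak form of Serre's theorem. We include it because the same proof gives it.

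\begin{prop}\label{prop_tower}
Let $A$ be an abelian group and $\xi \in H^n_c(Y_K, A)$. Assume either that $n=1$, or that $n=2$ and $\xi$ vanishes on $\MM_K$. For every prime number $\ell \nmid 2N$, the image of $\xi$ in $\widetilde{H}^n(A)$ is fixed by $\SL_2(F_{\ell})$.
\end{prop}
\begin{proof}
We write $\xi$ also for its image in $H^n(Y_K, A)$, and we fix cocycles $c_g$ as in Proposition \ref{prop_cocycle}. Let
$$h = \begin{pmatrix} 1 & 0 \\ \ell^{-1} & 1 \end{pmatrix} \in \GL_2(F_{\ell}) \subset \GL_2(\A).$$
As $\ell$ is odd, every element of $\OO_{\ell}$ is a sum of two units. The group generated by $h$ and $\GL_2(\OO_{\ell})$ thus contains $\smat{1}{0}{z}{1}$ for all $z \in \ell^{-1}\OO_{\ell}$, and hence contains $\SL_2(F_{\ell})$. Since $\GL_2(\OO_{\ell}) \subset K$, we only have to show that the class $\zeta = h\xi - \xi$ is zero in $\widetilde{H}^n(A)$. This class has level $K_h = K \cap hKh^{-1}$.

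\medskip
\noindent\emph{Choice of the triangles.} By fact (a) of section \ref{section_reminders} and weak approximation, $G \backslash \GL_2(\A)/K_h$ has a finite set $\mathcal{G}$ of representatives whose components at $\ell$ are trivial. Let $K^{\circ} = K \cap K(\ell)$. For $g \in \mathcal{G}$ and $i \in \{0,1,2\}$, put
$$X_{g,i} = \{ x \in P_g \cap F : x \in i + \ell \OO_{\ell} \}.$$
These three sets are disjoint, and they are non-empty by weak approximation. They are stable under $\Gamma_{g,K^{\circ}}$, because the elements of $G \cap gK^{\circ}g^{-1}$ are congruent to $1$ modulo $\ell$ in $\GL_2(\OO_{\ell})$. Let $\Sigma_g \subset X_{g,0} \times X_{g,1} \times X_{g,2}$ be the finite set given by Lemma \ref{lem_finite} for the group $\Gamma_{g,K^{\circ}}$.

\medskip
\noindent\emph{Choice of the unit.} For $g \in \mathcal{G}$, $(x_0,x_1,x_2) \in \Sigma_g$ and $i \neq j$, consider the projector $e_{ij} \in M_2(F)$ onto the line $x_i$ along the line $x_j$. There are finitely many of these. So there is an integer $M \geq 1$, prime to $\ell$, such that all the matrices $M g^{-1} e_{ij} g$ lie in $N \cdot M_2(\OO_{\q})$ at every prime $\q \nmid \ell$. Since $\OO^{\times}$ is infinite, we can choose a unit $\eta$ of infinite order, positive at the real places, with $\eta \equiv 1$ modulo $\ell M$. Put
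$$\theta = \eta - 1, \qquad a = \begin{pmatrix} 1 & 0 \\ 0 & \ell \theta \end{pmatrix} \in \GL_2(F_{\ell}) \subset \GL_2(\A).$$

Now fix $g \in \mathcal{G}$ and a triangle $(x_0,x_1,x_2) \in \Gamma_{g,K^{\circ}} \cdot \Sigma_g$. Let $t_{ij}$ be the matrices of Lemma \ref{key_lem} for this triangle and for $\eta_i = \eta^i$. They lie in $G$, since $\det t_{ij} = \eta^{i+j}$. We claim that
\begin{equation}\label{eq_claim}
t_{ij}\, g a \in g a h K \qquad \text{for all } i<j.
\end{equation}

\medskip
\noindent\emph{Proof of (\ref{eq_claim}) away from $\ell$.} We must show that the prime-to-$\ell$ component of $g^{-1} t_{ij} g$ lies in $K$. Translating the triangle by an element of $G \cap gK^{\circ}g^{-1}$ conjugates $g^{-1} t_{ij} g$ by an element of $K$, so we may assume that the triangle is in $\Sigma_g$. We then have
$$t_{ij} = 1 + (\eta^i - 1) e_{ij} + (\eta^j - 1) e_{ji}.$$
By the choice of $M$, at every $\q \nmid \ell$ the matrix $g^{-1} t_{ij} g$ is integral and congruent to $1$ modulo $N$. Its determinant is a unit, so its prime-to-$\ell$ component lies in $K(N) \subset K$.

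\medskip
\noindent\emph{Proof of (\ref{eq_claim}) at $\ell$.} We must show that $h^{-1} a^{-1} t_{ij} a \in \GL_2(\OO_{\ell})$. Evaluating on the vectors $(x_i,1)$ and $(x_j,1)$, one checks that
$$t_{ij} = \begin{pmatrix} \eta^i + \lambda x_j & -\lambda x_i x_j \\ \lambda & \eta^i - \lambda x_i \end{pmatrix}, \qquad \text{where } \lambda = \frac{\eta^i - \eta^j}{x_i - x_j}.$$
As $\theta \in \ell \OO$, we have $\eta^i - \eta^j \in (i-j)\theta + \ell\theta\OO$. We also have $x_i - x_j \in (i-j) + \ell\OO_{\ell}$, and $i-j$ is prime to $\ell$. Therefore $\lambda \in \theta(1 + \ell \OO_{\ell})$, whatever the pair $(i,j)$. It follows that
$$a^{-1} t_{ij} a = \begin{pmatrix} \eta^i + \lambda x_j & -\ell\theta\lambda x_i x_j \\ \lambda/(\ell\theta) & \eta^i - \lambda x_i \end{pmatrix} \in \begin{pmatrix} 1 + \ell\OO_{\ell} & \ell\OO_{\ell} \\ \ell^{-1} + \OO_{\ell} & 1 + \ell\OO_{\ell} \end{pmatrix}.$$
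Multiplying on the left by $h^{-1}$ subtracts $\ell^{-1}$ times the first row from the second. The result is integral and its determinant is a unit. This proves (\ref{eq_claim}).

\medskip
\noindent\emph{Comparison of the cocycles.} By (\ref{eq_P}), both $c_{ga}$ and $c_{gah}$ are cocycles on $C_{\bullet}(g)$. By (\ref{eq_equivariance}) and (\ref{eq_claim}), we have
\begin{equation}\label{eq_sides}
c_{gah}(t_{ij} \sigma) = c_{ga}(\sigma) \qquad \text{for all } \sigma \in C_n(g).
\end{equation}
The matrix $t_{ij}$ fixes $x_i$ and $x_j$. If $n=1$, we get at once $c_{gah}(x_i,x_j) = c_{ga}(x_i,x_j)$. If $n=2$, let $y$ and $y'$ be as in Lemma \ref{key_lem}. The tuples $(y,x_0,x_1,x_2)$ and $(y',x_0,x_1,x_2)$ belong to $C_3(g)$. Using the cocycle relation on the first one, then (\ref{eq_sides}) on each side, and then the cocycle relation on the second one, we obtain
\begin{align*}
c_{ga}(x_0,x_1,x_2) &= c_{ga}(y,x_1,x_2) - c_{ga}(y,x_0,x_2) + c_{ga}(y,x_0,x_1) \\
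&= c_{gah}(y',x_1,x_2) - c_{gah}(y',x_0,x_2) + c_{gah}(y',x_0,x_1) \\
&= c_{gah}(x_0,x_1,x_2).
\end{align*}
In both cases, $c_{gah} - c_{ga}$ vanishes on the $n$-dimensional faces of all the triangles in $\Gamma_{g,K^{\circ}} \cdot \Sigma_g$.

Let $K'' = K_h \cap a^{-1} K^{\circ} a$. The group $\Gamma' = \Gamma_{ga,K''}$ is contained in $\Gamma_{ga}$, in $\Gamma_{gah}$ and in $\Gamma_{g,K^{\circ}}$. By Lemma \ref{lem_finite}, the class of $c_{gah} - c_{ga}$ in $H^n(\Gamma', A)$ is zero. This class is the restriction of $\zeta_{ga}$. By fact (a), the elements $ga$ for $g \in \mathcal{G}$ again form a set of representatives of $G \backslash \GL_2(\A)/K_h$. Fact (b) now shows that $\zeta$ is zero in $\widetilde{H}^n(A)$.
\end{proof}

\subsection{Proof of Theorem \ref{main_thm}}

It remains to come back to the level $K$. All the cohomology groups below have coefficients in $\Fp$, and we omit these from the notation. Let $V^n_K$ be the kernel of $H^n(Y_K) \to \widetilde{H}^n$. Being finite-dimensional, it is the kernel of $H^n(Y_K) \to H^n(Y_{K'})$ for a suitable $K' = K(N')$. We keep the notation $\Delta$ of (\ref{eq_HS}).

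We first check that $H^1(Y_K)$ is Eisenstein. By (\ref{eq_HS}) we have $V^1_K = H^1(\Delta, H^0(Y_{K'}))$, which is Eisenstein by Lemma \ref{lem_eisenstein} (\ref{lem_eisenstein_ii}). Let $I$ be the image of $H^1_c(Y_K)$ in $H^1(Y_K)$. Its image in $\widetilde{H}^1$ is Eisenstein by Proposition \ref{prop_tower} and Lemma \ref{lem_eisenstein} (\ref{lem_eisenstein_i}), so $I$ is Eisenstein. Finally, $H^1(Y_K)/I$ embeds in $H^1(\partial Y_K)$ by (\ref{eq_boundary}), and is Eisenstein too.

Since $N$ and $K$ were arbitrary, this applies to $H^1(Y_{K'})$ for any $K' = K(N')$. By (\ref{eq_HS}), the space $V^2_K$ has a filtration whose two graded pieces are subquotients of $H^2(\Delta, H^0(Y_{K'}))$ and of $H^1(\Delta, H^1(Y_{K'}))$. Hence $V^2_K$ is Eisenstein.

Let $W \subset H^2_c(Y_K)$ be the space of classes vanishing on $\MM_K$. It is stable under $\T$ by Proposition \ref{prop_cocycle} (\ref{prop_cocycle_i}). Consider the maps
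$$W \to H^2(Y_K) \to \widetilde{H}^2 .$$
The kernel of the first is a subquotient of $H^1(\partial Y_K)$, and the kernel of the second is $V^2_K$. The image of $W$ in $\widetilde{H}^2$ is Eisenstein by Proposition \ref{prop_tower} and Lemma \ref{lem_eisenstein} (\ref{lem_eisenstein_i}). Thus $W$ is Eisenstein and $W_{\m} = 0$, which is (\ref{main_thm_ii}).

Let $Q = H_2(Y_K, \partial, \Z)/\MM_K$. By (\ref{eq_uct}), the $\T$-module $\Hom(Q, \Fp)$ is a quotient of $W$. So it has no non-zero element killed by $\m$, which means that $Q/\m Q = 0$. As $Q$ is finitely generated, Nakayama's lemma gives $Q_{\m} = 0$. This is (\ref{main_thm_i}). \qed

\subsection{Proof of Theorem \ref{thm_periods}}

Choose $N$ divisible by $\mathfrak{n}$. Let $\m$ be the kernel of the homomorphism $\T \to R/\p$ given by the eigenvalues of $f$. It is not Eisenstein, by Remark \ref{rems_main} (\ref{rem_galois}). Integration of $\omega_f^s/\Omega_f^s$, followed by reduction modulo $\p$, defines a homomorphism
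$$H_2(Y_K, \partial, \Z)/\m H_2(Y_K, \partial, \Z) \to R/\p ,$$
which is non-zero by the definition of $\Omega_f^s$. By Theorem \ref{main_thm} (\ref{main_thm_i}), the group $\MM_K$ maps onto its source. It is therefore non-zero on one of the generators $\{\alpha, \infty; \gamma\}_g$ of $\MM_K$. \qed

\end{document}
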